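\documentclass[11pt,a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,mathrsfs}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\HH}{\mathfrak{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\NN}{\mathscr{N}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\qed}{\nopagebreak\hspace*{\fill}$\blacksquare$\par\medskip}

\begin{document}

\begin{center}
{\Large\bf Gradient-free second order Poincar\'e inequalities\\[2pt] and high-dimensional CLTs on Wiener space}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
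\end{center}

{\small\noindent{\bf Abstract:} We show that the distance from a Wiener functional to the Gaussian law is controlled by the second moment of the operator norm of its second derivative, with no factor involving the first derivative. For random vectors we obtain such estimates in the quadratic Wasserstein, total variation and Hellinger distances, with constants that do not depend on the dimension. Two applications are given: (i) to a dimension-free fourth moment theorem, and (ii) to vectors of functionals of Gaussian subordinated fields.}

\section{Introduction}

Let $X$ be an isonormal Gaussian process over a real separable Hilbert space $\HH$, and let $D$ be the Malliavin derivative (see Section \ref{S:pre}). According to the {\sl Gaussian Poincar\'e inequality}, every $F\in\D^{1,2}$ satisfies
\begin{equation}\label{P}
\Var F\leq E\|DF\|_\HH^2 .
\end{equation}
Thus $F$ is nearly constant as soon as $DF$ is small. Since $D^2F=0$ forces $F$ to be Gaussian, one expects $F$ to be nearly Gaussian when $D^2F$ is small. Estimates to this effect, known as {\sl second order Poincar\'e inequalities}, were introduced by Chatterjee \cite{Ch} for functions of finitely many variables. Nourdin, Peccati and Reinert \cite[Theorem 1.1]{NPR} established the following version on Wiener space. If $F\in\D^{2,4}$ has variance $\sigma^2>0$, and $Z$ is Gaussian with the same mean and variance, then
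\begin{align}
W_1(F,Z)&\leq \frac{\sqrt{10}}{2\sigma}\,E[\|D^2F\|_{op}^4]^{\frac14}\,E[\|DF\|_\HH^4]^{\frac14},\label{oldW}\\
d_{TV}(F,Z)&\leq \frac{\sqrt{10}}{\sigma^2}\,E[\|D^2F\|_{op}^4]^{\frac14}\,E[\|DF\|_\HH^4]^{\frac14},\label{oldTV}
\end{align}
the second bound being stated for $F$ with a density. Here $W_p$ is the Wasserstein distance of order $p$ and $d_{TV}$ is the total variation distance.

The main later refinement is due to Vidotto \cite{Vi}, who adapted an idea of Last, Peccati and Schulte \cite{LPS} in order to avoid the operator norm. For $\HH=L^2(A,\mu)$ and $F=(F_1,\ldots,F_d)$, put
\begin{equation}\label{Vid}
\cV(F)^2=\sum_{i,j=1}^d\int_{A^2}\big\|(D^2F_i\otimes_1D^2F_i)(x,y)\big\|_{L^2(\Omega)}\big\|D_xF_j\,D_yF_j\big\|_{L^2(\Omega)}\,\mu(dx)\mu(dy).
\end{equation}
It is proved in \cite{Vi} that $d_{TV}(F,Z)\leq4\cV(F)/\sigma^2$ when $d=1$, and that $W_1(F,Z)\leq2\sqrt d\,\cV(F)$ when $F$ has identity covariance. See \cite{VZ} for Hilbert space valued functionals.

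Each of these bounds multiplies the second derivative by the first one. This has a cost: by (\ref{P}), the ratio $E[\|DF\|_\HH^4]^{1/4}/\sigma$ is never less than one, and it can be arbitrarily large. One may therefore ask whether the smallness of $\|D^2F\|_{op}/\sigma$ is enough, by itself, to imply a central limit theorem (CLT). Our first result shows that it is.

\begin{theorem}[Gradient-free second order Poincar\'e inequality]\label{T1}
Let $F\in\D^{2,2}$ have mean $m$ and variance $\sigma^2>0$, and let $Z\sim\NN(m,\sigma^2)$. Then
\begin{align}
W_2(F,Z)&\leq E[\|D^2F\|_{op}^2]^{\frac12},\label{newW}\\
d_{TV}(F,Z)&\leq\frac2\sigma\,E[\|D^2F\|_{op}^2]^{\frac12}.\label{newTV}
\end{align}
Moreover,
\begin{equation}\label{sharp}
\inf_{s\geq0}W_2\big(F,\NN(m,s^2)\big)^2\leq\frac12\,E\|D^2F\|_{op}^2,
\end{equation}
and the constant $\frac12$ is the best possible.
\end{theorem}

Relations (\ref{newW})--(\ref{newTV}) imply (\ref{oldW})--(\ref{oldTV}), with smaller constants. In Section \ref{SS:opt} we check that the second moment cannot be replaced by a lower one. We also give a sequence for which the new bounds tend to zero, while (\ref{oldW}), (\ref{oldTV}) and (\ref{Vid}) tend to infinity.

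For random vectors there is a further difficulty, since Stein's method does not directly reach the total variation distance when $d\geq2$. The multidimensional inequalities of \cite{NPR,Vi} concern $W_1$, and the estimates of Nourdin, Peccati and Yang \cite{NPY} concern convex sets, with a constant that grows with $d$. Total variation bounds are known on Wiener chaos (see Section \ref{S:chaos}). They can also be derived from bounds in weaker distances, with a loss in the exponent, if one controls the Malliavin determinant (see e.g. \cite{BCP,KZ}). Our second result requires neither. Writing $(T_u)$ for the Ornstein--Uhlenbeck semigroup, set
\begin{align*}
\cE(F)^2&=E\Big[\text{sum of the $d$ largest eigenvalues of }\sum_{i=1}^d(D^2F_i)^2\Big]\ \leq\ d\,E\Big\|\sum_{i=1}^d(D^2F_i)^2\Big\|_{op},\\
\Theta(F)^2&=\sup_{0\leq u\leq\infty}\ \sum_{i,j=1}^dE\big\|\langle T_uD^2F_i,T_uDF_j\rangle_\HH\big\|_\HH^2\ \in[0,\infty].
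\end{align*}
For $d=1$ one has $\cE(F)^2=E\|D^2F\|_{op}^2$. We shall see that $\Theta(F)\leq\cV(F)$.

\begin{theorem}[Multidimensional inequalities]\label{T2}
Let $d\geq1$, let $F=(F_1,\ldots,F_d)$ be a centered vector with components in $\D^{2,2}$ and with a possibly singular covariance matrix $\Sigma$, and let $Z\sim\NN_d(0,\Sigma)$. Then
\begin{equation}\label{multiW}
W_2(F,Z)\leq\sqrt2\,\cE(F).
\end{equation}
If $\Sigma$ is the identity, and $d_H$ denotes the Hellinger distance, then
\begin{equation}\label{multiH}
d_{TV}(F,Z)\leq d_H(F,Z)\leq32\,\min\{\cE(F),\Theta(F)\}.
\end{equation}
\end{theorem}

Any invertible $\Sigma$ is covered by applying (\ref{multiH}) to $\Sigma^{-1/2}F$. For identity covariance, (\ref{multiW}) is smaller than the $W_1$ bound of \cite[Theorem 7.1]{NPR} by a factor of at least $\sqrt d$. To our knowledge, (\ref{multiH}) is the first second order Poincar\'e inequality in total variation for general vectors. Its dependence on the dimension is of the right order: it gives the exact threshold for the Gaussian approximation of Wishart matrices (Remark \ref{R:wishart}).

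The proofs represent $F$ as the terminal value of a Brownian martingale. For $W_2$ we couple this martingale with one having deterministic volatility, as Eldan, Mikulincer and Zhai \cite{EMZ} did for sums of independent vectors. The gradient disappears because we apply (\ref{P}) to the volatility itself, rather than to its square. For (\ref{multiH}) we follow in time the Gaussian law whose mean and covariance are the conditional mean and covariance of $F$. The idea of controlling a conditional covariance process through a trace potential comes from Eldan's stochastic localization \cite{El}.

\smallskip

We proceed as follows. Section \ref{S:pre} sets up the notation and the martingale. Section \ref{S:tools} contains the Poincar\'e-type estimates and the bounds on distances from which everything else follows. Theorems \ref{T1} and \ref{T2} are proved in Sections \ref{S:T1} and \ref{S:T2}. Sections \ref{S:chaos} and \ref{S:sub} treat the two applications.

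\section{Preliminaries}\label{S:pre}

We use the standard notation of Malliavin calculus, for which we refer to \cite{NPbook,Nu}. A {\sl polynomial functional} is a polynomial in $X(h_1),\ldots,X(h_n)$, where $h_1,\ldots,h_n\in\HH$ are orthonormal. Such functionals are dense in each Sobolev space $\D^{k,p}$. The semigroup $T_u$ acts on Hilbert space valued functionals by {\sl Mehler's formula}
\begin{equation}\label{mehler}
T_uY=E'\big[Y(e^{-u}X+\sqrt{1-e^{-2u}}X')\big],\qquad0\leq u\leq\infty,
\end{equation}
where $E'$ integrates out an independent copy $X'$ of $X$. It is a contraction on every $L^p$, and it is strongly continuous on $L^2$ for $u\in[0,\infty]$.

For random vectors $Y,Z$, we let $W_p(Y,Z)$ be the infimum of $E[|Y-Z|^p]^{1/p}$ over all couplings, $|\cdot|$ being the Euclidean norm. If their laws have densities $y,z$ with respect to a common measure, then
\[
d_{TV}(Y,Z)=\frac12\int|y-z|,\qquad d_H(Y,Z)^2=\int(\sqrt y-\sqrt z)^2.
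\]
Recall that $d_{TV}\leq d_H\leq\sqrt{2d_{TV}}$, and that both distances are lower semicontinuous under weak convergence. Also, $d_{TV}(Y,Z)$ is the supremum of $|Eh(Y)-Eh(Z)|$ over continuous $h$ with values in $[0,1]$.

Given $F=(F_1,\ldots,F_d)$, we view $DF$ as the operator $z\mapsto\sum_jz_jDF_j$ from $\R^d$ to $\HH$, and $D^2F$ as a $d$-tuple of self-adjoint Hilbert--Schmidt operators on $\HH$. For such a tuple $H=(H^1,\ldots,H^d)$ and a linear map $V:\R^d\to\HH$, define
\[
\|H\|_{(d)}^2=\sup_{\substack{U:\R^d\to\HH\\ \|U\|_{op}\leq1}}\sum_i\|H^iU\|_{HS}^2,\qquad
\Xi(V,H)=\sum_i\big\|H^iV(\Id+V^*V)^{-1/2}\big\|_{HS}^2.
\]
Then $\|\cdot\|_{(d)}$ is a norm. By Ky Fan's maximum principle, $\|H\|_{(d)}^2$ is the sum of the $d$ largest eigenvalues of $\sum_i(H^i)^2$, completed with zeros if $\dim\HH<d$. In particular $\|H\|_{(d)}^2\leq\sum_i\|H^i\|_{HS}^2$ and $\cE(F)^2=E\|D^2F\|_{(d)}^2$. The two bounds in (\ref{multiH}) will be obtained together, by means of
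\[
\Lambda(F)^2=\sup_{0\leq u\leq\infty}E\,\Xi(T_uDF,T_uD^2F).
\]
Both $V(\Id+V^*V)^{-1/2}$ and $(\Id+V^*V)^{-1/2}$ are contractions. Hence $\Xi(V,H)$ is at most $\|H\|_{(d)}^2$, and also at most $\sum_i\|H^iV\|_{HS}^2$. Together with (\ref{mehler}) and Jensen's inequality, this gives
\begin{equation}\label{Lmin}
\Lambda(F)\leq\min\{\cE(F),\Theta(F)\}.
\end{equation}

\begin{lemma}\label{L:approx}
Let $F\in(\D^{2,2})^d$ be centered. There are centered polynomial vectors $F^\ell$ converging to $F$ in $(\D^{2,2})^d$, with identity covariance if $F$ has identity covariance, such that $\cE(F^\ell)\to\cE(F)$ and $\limsup_\ell\Lambda(F^\ell)\leq\Lambda(F)$.
\end{lemma}
{\it Proof}. Take any polynomial approximations and center them. If $F$ has identity covariance, multiply them by the inverse square roots of their covariance matrices, which tend to $\Id$. The claim on $\cE$ holds because $\cE$ is a continuous seminorm on $(\D^{2,2})^d$.

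Next, choose $u_\ell$ attaining the supremum in $\Lambda(F^\ell)^2$ up to $1/\ell$. Pass to a subsequence which realizes the upper limit and along which $u_\ell\to u\in[0,\infty]$. Then $(T_{u_\ell}DF^\ell,T_{u_\ell}D^2F^\ell)\to(T_uDF,T_uD^2F)$ in $L^2$. Since $\Xi$ is continuous and bounded by $\sum_i\|H^i\|_{HS}^2$, uniform integrability shows that the expectations of $\Xi$ converge to $E\,\Xi(T_uDF,T_uD^2F)\leq\Lambda(F)^2$. \qed

Now let $F$ be a centered polynomial vector. Since only laws matter, we may write $F=f(B_1)$, where $f:\R^n\to\R^d$ is a polynomial and $B$ is a standard Brownian motion in $\R^n$. By adding dummy variables we assume that $n\geq d$. Let $E_t$ be the conditional expectation given $(B_s)_{s\leq t}$, and define, for $0\leq t\leq1$,
\[
M_t=E_t[F],\qquad V_t^i=E_t[\nabla f_i(B_1)],\qquad H_t^i=E_t[{\rm Hess}\,f_i(B_1)].
\]
Let $V_t$ be the $n\times d$ matrix with columns $V_t^i$, and set
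\[
G_t=V_t^*V_t,\qquad S_t=G_t^{1/2}.
\]
The processes $M,V,H,G$ are polynomials in $(t,B_t)$. For a function of $(t,B_t)$, we denote by $\partial_k$ the derivative in the $k$th space variable and by $\nabla$ the space gradient. If $(e_k)$ is the canonical basis of $\R^n$, then $\partial_kV_t^i=H_t^ie_k$, and $\partial_kE_t[G_s]=E_t[\partial_kG_s]$ for $s\geq t$. By It\^o's formula and It\^o's isometry,
\begin{equation}\label{mart}
dM_t=V_t^*dB_t,\qquad dV_t^i=H_t^i\,dB_t,\qquad\int_0^1E[G_t]\,dt=\Sigma.
\end{equation}
By (\ref{mehler}), the pair $(V_t,H_t)$ is distributed as $(T_uDF,T_uD^2F)$, written in coordinates, where $e^{-2u}=t$. Consequently,
\begin{equation}\label{jensen}
E\|H_t\|_{(d)}^2\leq\cE(F)^2,\qquad E\,\Xi(V_t,H_t)\leq\Lambda(F)^2.
\end{equation}

Finally, we need the conditional covariance matrix of $F$ and its rescaled version,
\[
C_t=\int_t^1E_t[G_s]\,ds,\qquad K_t=\frac{C_t}{1-t}.
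\]
These are again polynomials in $(t,B_t)$, and $K_0=\Sigma$. For each $z\in\R^d$ the process $|V_sz|^2$ is a submartingale, so that, in the order of symmetric matrices,
\begin{equation}\label{KG}
K_t\succeq G_t.
\end{equation}
Since $C_t+\int_0^tG_sds$ is a martingale, we have for $t<1$
\begin{equation}\label{dK}
dC_t=-G_t\,dt+\sum_k\partial_kC_t\,dB_t^k,\qquad dK_t=\frac{K_t-G_t}{1-t}\,dt+\sum_k\partial_kK_t\,dB_t^k.
\end{equation}
When $t<1$ and $K_t$ is invertible, we write
\[
R_t^k=K_t^{-1/2}(\partial_kK_t)K_t^{-1/2}=C_t^{-1/2}(\partial_kC_t)C_t^{-1/2},\qquad\chi_t^2=\sum_k\|R_t^k\|_{HS}^2.
\]

\section{Poincar\'e-type estimates and bounds on distances}\label{S:tools}

In this section $F=f(B_1)$ is a centered polynomial vector, and the above notation is in force.

\subsection{Poincar\'e-type estimates}

\begin{proposition}\label{P:main}
Fix $t\in[0,1)$.
\begin{enumerate}
\item With $c_1=1$, and $c_d=2$ for $d\geq2$, one has
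\begin{equation}\label{est1}
E\|S_t-ES_t\|_{HS}^2\leq c_d\,t\,\cE(F)^2.
\end{equation}
\item If $d=1$, then
\begin{equation}\label{est2}
E\Big|\langle V_t,V_1\rangle-E|V_t|^2\Big|\leq2\,\cE(F)\,E[|V_t|^2]^{\frac12}.
\end{equation}
\item For every $d$,
\begin{equation}\label{est3}
E\big[\chi_t^2\,\ind_{\{K_t\succeq\frac12\Id\}}\big]\leq24\,\Lambda(F)^2.
\end{equation}
\end{enumerate}
\end{proposition}
{\it Proof}.
\begin{enumerate}
\item The computation is an infinitesimal form of the Araki--Yamagami inequality \cite{AY}, in which we keep track of the range of $V_t$. We drop the index $t$. For $\eta>0$, the matrix $S^\eta=(G+\eta\,\Id)^{1/2}$ is a smooth function of $B_t$, and $U=V(S^\eta)^{-1}$ is a contraction. We claim that, pointwise,
\begin{equation}\label{AY}
\sum_{i,j}|\nabla S^\eta_{ij}|^2\leq c_d\|H\|_{(d)}^2.
\end{equation}
Both sides are unchanged if $f$ is multiplied by a fixed orthogonal $d\times d$ matrix. We may thus assume that, at the point under consideration, $S^\eta$ is diagonal with entries $\lambda_i>0$. At this point $V^j=\lambda_jU^j$, where $U^j$ is the $j$th column of $U$. Differentiating $(S^\eta)^2=G+\eta\,\Id$, we find
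\[
(\lambda_i+\lambda_j)\nabla S^\eta_{ij}=H^iV^j+H^jV^i=\lambda_jH^iU^j+\lambda_iH^jU^i.
\]
So $\nabla S^\eta_{ij}$ is a convex combination of $H^iU^j$ and $H^jU^i$. Its squared norm is at most $|H^iU^j|^2+|H^jU^i|^2$, and equals $|H^iU^i|^2$ when $i=j$. Summing over $i,j$ proves (\ref{AY}). Now apply the Poincar\'e inequality for $B_t\sim\NN_n(0,t\,\Id)$ to each entry of $S^\eta$, use (\ref{jensen}), and let $\eta\to0$.

\item Put $a=|V_t|=S_t$ and $b=E[a^2]^{1/2}$. We may assume $b>0$. Let $v=V_t/a$, with $v=0$ if $a=0$, and let
\[
\xi=\langle v,V_1-V_t\rangle=\int_t^1\langle H_sv,dB_s\rangle.
\]
Then $E_t\xi=0$, and $E\xi^2\leq(1-t)\cE(F)^2$ by (\ref{jensen}). We factorize
\[
\langle V_t,V_1\rangle-b^2=a^2+a\xi-b^2=(a+b)\Big((a-b)+\frac a{a+b}\,\xi\Big).
\]
The two terms in the last factor are orthogonal in $L^2$, and $E(a\pm b)^2=2b(b\pm Ea)$. By the Cauchy--Schwarz inequality, and since $Ea\leq b$,
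\[
\big(E|\langle V_t,V_1\rangle-b^2|\big)^2\leq2b(b+Ea)\big(2b(b-Ea)+E\xi^2\big)\leq4b^2\big(\Var\,a+E\xi^2\big).
\]
By (\ref{est1}), $\Var\,a\leq t\,\cE(F)^2$, and (\ref{est2}) follows.

\item Write $\bar E[Y_s]=\frac1{1-t}\int_t^1E_t[Y_s]ds$. This is an average with respect to a probability measure, and $K_t=\bar E[G_s]$. We have $\partial_kK_t=Y^k+(Y^k)^*$, where $Y^k$ is the matrix whose $i$th row is the vector $y^{ik}=\bar E[V_s^*H_s^ie_k]\in\R^d$. If $K_t\succeq\frac12\Id$, then $K_t^{-1}\preceq2\,\Id$ and $K_t^{-1}\preceq3(\Id+K_t)^{-1}$. On this event, therefore,
\begin{equation}\label{chi1}
\chi_t^2\leq8\sum_k\|Y^kK_t^{-1/2}\|_{HS}^2\leq24\sum_{i,k}\big\langle y^{ik},(\Id+K_t)^{-1}y^{ik}\big\rangle.
\end{equation}
Let $U_s=V_s(\Id+G_s)^{-1/2}$. For every $z\in\R^d$, the Cauchy--Schwarz inequality gives
\[
\langle y^{ik},z\rangle^2=\Big(\bar E\big\langle U_s^*H_s^ie_k,(\Id+G_s)^{1/2}z\big\rangle\Big)^2\leq\bar E\big[|U_s^*H_s^ie_k|^2\big]\,\langle z,(\Id+K_t)z\rangle.
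\]
Taking $z=(\Id+K_t)^{-1}y^{ik}$, we see that the last sum in (\ref{chi1}) is at most
\[
\sum_{i,k}\bar E\big[|U_s^*H_s^ie_k|^2\big]=\bar E\big[\Xi(V_s,H_s)\big].
\]
It remains to take expectations and to use (\ref{jensen}). \qed
\end{enumerate}

The next lemma provides the potential that will keep $K_t$ away from singular matrices.

\begin{lemma}\label{L:pot}
Let $\phi(x)=(1-x)_+^3$. The function $\Phi(K)=\tr\,\phi(K)$ is of class $C^2$ on symmetric matrices. If $K$ is positive definite and $A$ is symmetric, then
\[
\Phi'(K)[A]\leq0\ \text{ whenever }A\succeq0,\qquad\Phi''(K)[A,A]\leq\frac89\|K^{-1/2}AK^{-1/2}\|_{HS}^2.
\]
\end{lemma}
{\it Proof}. In an orthonormal eigenbasis of $K$, with eigenvalues $\lambda_i$, one has the classical formulae
\[
\Phi'(K)[A]=\tr(\phi'(K)A),\qquad\Phi''(K)[A,A]=\sum_{i,j}\frac{\phi'(\lambda_i)-\phi'(\lambda_j)}{\lambda_i-\lambda_j}A_{ij}^2,
\]
where the quotient means $\phi''(\lambda_i)$ if $\lambda_i=\lambda_j$. (They are checked directly for monomials. They extend to $\phi\in C^2$, together with the $C^2$ regularity of $\Phi$, by polynomial approximation in $C^2$ on compact intervals.) The first claim follows from $\phi'\leq0$. For the second, note that $\phi''(x)=6(1-x)_+\leq\frac89x^{-2}$ for $x>0$. Averaging this inequality between $\lambda_i$ and $\lambda_j$ bounds the quotient by $\frac89(\lambda_i\lambda_j)^{-1}$. \qed

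\subsection{Bounds on the total variation and Hellinger distances}

In dimension one we combine Stein's method with the Clark--Ocone formula, as in \cite{PT}. We include the proof because the bound is usually stated with an extra factor $2$.

\begin{proposition}\label{P:stein}
Suppose that $d=1$, $E[F^2]=1$ and $Z\sim\NN(0,1)$. Then
\[
d_{TV}(F,Z)\leq\int_0^1E\Big|\langle V_t,V_1\rangle-E|V_t|^2\Big|\,dt.
\]
\end{proposition}
{\it Proof}. Let $h:\R\to[0,1]$ be continuous. The function $g(x)=e^{x^2/2}\int_{-\infty}^x(h(y)-Eh(Z))e^{-y^2/2}dy$ solves $g'(x)-xg(x)=h(x)-Eh(Z)$. For $x\geq0$ it follows that
\[
g'(x)=h(x)-\theta\,E[h(Z)\,|\,Z>x]-(1-\theta)Eh(Z),\qquad\theta=|x|e^{x^2/2}\int_{|x|}^\infty e^{-y^2/2}dy\in[0,1].
\]
For $x<0$ the same identity holds with the conditioning $Z<x$. Hence $|g'|\leq1$. The Clark--Ocone formula reads $g(F)=Eg(F)+\int_0^1\langle E_t[g'(F)V_1],dB_t\rangle$. In view of (\ref{mart}),
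\[
Eh(F)-Eh(Z)=E[g'(F)-Fg(F)]=\int_0^1E\Big[g'(F)\big(E|V_t|^2-\langle V_t,V_1\rangle\big)\Big]dt,
\]
which gives the result. \qed

In higher dimensions, Stein's method is replaced by the following statement.

\begin{theorem}\label{T:hell}
Suppose that $\Sigma=\Id$ and $Z\sim\NN_d(0,\Id)$. If $E[\chi_t^2\ind_{\{K_t\succeq\frac12\Id\}}]\leq Q$ for all $t\in[0,1)$, then
\[
d_H(F,Z)\leq\frac{13}2\sqrt Q.
\]
\end{theorem}
{\it Proof}. Let $\tau$ be the first time $t<1$ at which the smallest eigenvalue of $K_t$ equals $\frac12$, with $\tau=1$ if there is no such time. Since $K_0=\Id$, we have $E[\chi_t^2\ind_{\{t<\tau\}}]\leq Q$. Take $Z$ independent of $B$, and set
\[
Y_t=M_{t\wedge\tau}+C_{t\wedge\tau}^{1/2}Z,\qquad0\leq t\leq1.
\]
This process is continuous, $Y_0=Z$, and $Y_1=F$ on $\{\tau=1\}$. We compare $Y_1$ first with $F$ and then with $Z$.

\smallskip
\noindent{\sl Step 1: the probability of stopping.} Apply It\^o's formula to $\Phi(K_{t\wedge\tau})$ for $t<1$, noting that $\Phi(K_0)=0$. By (\ref{KG}) and Lemma \ref{L:pot}, the drift in (\ref{dK}) makes a nonpositive contribution. The stochastic integral is a martingale, since $\phi'$ is bounded on $[0,\infty)$. Hence
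\[
E\,\Phi(K_{t\wedge\tau})\leq\frac49\int_0^tE[\chi_s^2\ind_{\{s<\tau\}}]\,ds\leq\frac49Q.
\]
Now $\Phi\geq0$, and $\Phi(K_\tau)\geq\frac18$ on $\{\tau<1\}$. Letting $t\to1$ gives $P(\tau<1)\leq\frac{32}9Q$, so that
\begin{equation}\label{H1}
d_H(F,Y_1)\leq\sqrt{2P(\tau<1)}\leq\frac83\sqrt Q.
\end{equation}

\noindent{\sl Step 2: the evolution of the density.} Let $p(x;m,C)$ be the density of $\NN_d(m,C)$, and put $p_t(x)=p(x;M_t,C_t)$. For $t<1$, the vector $Y_t$ has density $\nu_t(x)=E[p_{t\wedge\tau}(x)]$, and $\gamma:=\nu_0$ is the density of $Z$. We indicate derivatives of $p$ in the coordinates of $m$ by upper indices. By the heat equation, the derivative of $p$ with respect to $C$, in a symmetric direction $A$, is $\frac12\sum_{i,j}A_{ij}p^{ij}$.

Fix $x$ and apply It\^o's formula to $p_t(x)$, using (\ref{mart}) and (\ref{dK}). The term $\frac12\sum(G_t)_{ij}p_t^{ij}$, produced by the quadratic variation of $M$, cancels with the term produced by the drift of $C$. The remaining drift is $(\alpha_t+\beta_t)p_t$, where
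\[
\alpha_tp_t=\frac12\sum_k\sum_{i,j,l}(\partial_kC_t)_{ij}(V_t)_{kl}\,p_t^{ijl},\qquad
\beta_tp_t=\frac18\sum_k\sum_{i,j,l,r}(\partial_kC_t)_{ij}(\partial_kC_t)_{lr}\,p_t^{ijlr}.
\]
For $s\leq t\wedge\tau$ we have $C_s\succeq\frac{1-t}2\Id$. All the derivatives of $p$ involved are then bounded, and the stochastic integrals are martingales. Thus, for $t<1$,
\begin{equation}\label{evol}
\nu_t(x)=\gamma(x)+\int_0^tE\big[\ind_{\{s<\tau\}}(\alpha_s(x)+\beta_s(x))p_s(x)\big]ds.
\end{equation}

In the variable $y=C_s^{-1/2}(x-M_s)$, the measure $p_s(x)dx$ is standard Gaussian. The functions $\alpha_s$ and $\beta_s$ are the inner products of the Hermite tensors $(-1)^q\nabla^q\gamma(y)/\gamma(y)$, for $q=3$ and $q=4$ respectively, with
\[
\frac12\sum_kR_s^k\otimes(C_s^{-1/2}V_s^*e_k)\qquad\text{and}\qquad\frac18\sum_kR_s^k\otimes R_s^k.
\]
By (\ref{KG}), $\|C_s^{-1/2}V_s^*\|_{op}\leq(1-s)^{-1/2}$. The Euclidean norms of these two tensors are therefore at most $\frac12\chi_s(1-s)^{-1/2}$ and $\frac18\chi_s^2$. The inner product of the $q$th Hermite tensor with a tensor $A$ has mean zero and second moment at most $q!\|A\|^2$ under $\gamma$. Hence, for $s<\tau$,
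\begin{equation}\label{herm}
\int\alpha_s^2p_s\leq\frac{3\chi_s^2}{2(1-s)},\qquad\int|\beta_s|p_s\leq\frac{\sqrt6}4\chi_s^2,\qquad\int\beta_sp_s=0.
\end{equation}

\noindent{\sl Step 3: integration in time.} After taking expectations, (\ref{herm}) controls $\alpha$ in $L^2$ but $\beta$ only in $L^1$. A quantity suited to both is the triangular discrimination
\[
\Delta_t=\int\frac{(\nu_t-\gamma)^2}{\nu_t+\gamma},\qquad\text{which satisfies}\quad d_H(Y_t,Z)^2\leq\Delta_t\leq2.
\]
Let $r_t=(\nu_t-\gamma)/(\nu_t+\gamma)\in[-1,1]$. The derivative of the integrand with respect to $\nu_t$ is $w_t=2r_t-r_t^2$, and $|w_t+1|\leq2$. Since $(2-r)^2(1+r)\leq4$ on $[-1,1]$,
\begin{equation}\label{w}
\int w_t^2\nu_t=\frac12\int r_t^2(2-r_t)^2(1+r_t)(\nu_t+\gamma)\leq2\Delta_t.
\end{equation}
We use (\ref{evol}), the chain rule for each fixed $x$, and Fubini's theorem, which is justified by (\ref{herm}). This yields
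\[
\Delta_t=\int_0^tE\Big[\ind_{\{s<\tau\}}\int w_s\alpha_sp_s\Big]ds+\int_0^tE\Big[\ind_{\{s<\tau\}}\int(w_s+1)\beta_sp_s\Big]ds.
\]
The function $w_s$ is deterministic and $E[\ind_{\{s<\tau\}}p_s]\leq\nu_s$. By the Cauchy--Schwarz inequality, (\ref{herm}) and (\ref{w}),
\[
\Delta_t\leq\int_0^t\sqrt{\frac{3Q\Delta_s}{1-s}}\,ds+\frac{\sqrt6}2Q.
\]
So the finite number $\delta=\sup_{t<1}\sqrt{\Delta_t}$ satisfies $\delta^2\leq2\sqrt{3Q}\,\delta+\frac{\sqrt6}2Q$, whence
\[
\delta\leq\Big(\sqrt3+\sqrt{3+\sqrt6/2}\Big)\sqrt Q\leq3.8\sqrt Q.
\]
By lower semicontinuity, $d_H(Y_1,Z)\leq3.8\sqrt Q$. Adding (\ref{H1}) completes the proof. \qed

\section{Proof of Theorem \ref{T1} and optimality}\label{S:T1}

\subsection{Proof of Theorem \ref{T1}}

By translation and scaling we take $m=0$ and $\sigma=1$. By Lemma \ref{L:approx}, the continuity of $W_2$ under $L^2$ convergence and the lower semicontinuity of $d_{TV}$, it suffices to prove the three inequalities for polynomial $F$.

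Proposition \ref{P:stein}, (\ref{est2}) and (\ref{mart}) give
\[
d_{TV}(F,Z)\leq2\cE(F)\int_0^1E[|V_t|^2]^{\frac12}dt\leq2\cE(F),
\]
which is (\ref{newTV}).

Next, let $O_t=V_t/|V_t|$, with $O_t=e_1$ if $V_t=0$. By L\'evy's theorem, $\widetilde B_t=\int_0^t\langle O_s,dB_s\rangle$ is a Brownian motion, and $F=\int_0^1S_t\,d\widetilde B_t$. The random variable $Z'=\int_0^1E[S_t]\,d\widetilde B_t$ is centered Gaussian, with some variance $s^2>0$. By (\ref{est1}),
\[
E(F-Z')^2=\int_0^1\Var(S_t)\,dt\leq\frac12\cE(F)^2,
\]
which proves (\ref{sharp}). The middle term equals $1-s^2$, and $F-Z'$ is orthogonal to $Z'$. Therefore
\[
W_2(F,Z)^2\leq E(F-Z'/s)^2=(1-s^2)+(1-s)^2\leq2(1-s^2)\leq\cE(F)^2,
\]
which is (\ref{newW}).

To see that $\frac12$ is optimal, let $N=X(h)$ with $\|h\|_\HH=1$, and consider
\begin{equation}\label{ex}
F_a=f_a(N),\qquad f_a(x)=ax+\tfrac12(x^2-1),\qquad a\to\infty.
\end{equation}
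Here $\|D^2F_a\|_{op}=1$. The variable $\widehat F_a=f_a(\max(N,-a))$ is a nondecreasing function of $N$, and $\varepsilon_a=\|F_a-\widehat F_a\|_{L^2}\to0$. Monotone couplings are optimal on the line. Hence, for every $s\geq0$,
\[
W_2(F_a,sN)\geq\|\widehat F_a-sN\|_{L^2}-\varepsilon_a\geq\|F_a-sN\|_{L^2}-2\varepsilon_a\geq\frac1{\sqrt2}-2\varepsilon_a,
\]
and the claim follows. \qed

\subsection{Optimality and complements}\label{SS:opt}

Below, $N,N_1,N_2,\ldots$ are the images under $X$ of orthonormal vectors.

\begin{remark}{\rm
\begin{enumerate}
\item {\sl The gain over earlier bounds is unbounded.} Let $F=n^{-1/2}\sum_{k\leq n}\sin(\lambda N_k)$ with $\lambda=n^{1/5}$. Then $\sigma^2\to\frac12$, and the $L^2$ and $L^4$ norms of $\|D^2F\|_{op}$ are of order $\lambda^2/\sqrt n$. So Theorem \ref{T1} gives the rate $n^{-1/10}$. On the other hand, $E\|DF\|_\HH^2\sim\lambda^2/2$ and $\cV(F)^2\geq E\|\langle D^2F,DF\rangle_\HH\|_\HH^2\sim\lambda^6/(8n)$. The right-hand sides of (\ref{oldW}) and (\ref{oldTV}), as well as $\cV(F)$, thus grow at least like $n^{1/10}$.

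\item {\sl The order of (\ref{newTV}) is attained.} In (\ref{ex}) one has $\sigma^2=a^2+\frac12$, and Taylor's formula gives $E\sin(F_a/\sigma)=-e^{-1/2}/(2a)+O(a^{-2})$. Both sides of (\ref{newTV}) are therefore of order $1/a$.

\item {\sl The second moment is needed.} Let $F=(N-a)_+^2$ and $\pi_a=P(N>a)$. As $a\to\infty$, we have $\sigma^2\sim24\pi_a/a^4$, while $E[\|D^2F\|_{op}^p]^{1/p}=2\pi_a^{1/p}=o(\sigma)$ for each $p<2$. However, $(F-EF)/\sigma\to0$ in probability. Hence neither (\ref{newW}) nor (\ref{newTV}) holds with an $L^p$ norm, $p<2$, whatever the constant.

\item {\sl Relative entropy cannot replace $d_H^2$ in Theorem \ref{T2}.} Let $g$ be smooth and compactly supported, with $g(x)=x$ near the origin. The variable $F=a\,g(N/a)$ has variance tending to $1$, and $\|D^2F\|_{op}=O(1/a)$. Yet it has an atom, so its relative entropy with respect to any Gaussian law is infinite.
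\end{enumerate}}
\end{remark}

\begin{remark}{\rm
The same coupling shows that, for every even $p\geq2$ and $F\in\D^{2,p}$,
\[
W_p(F,Z)\leq\sqrt2\,(p-1)\,\cE_p,\qquad\text{where }\cE_p=E[\|D^2F\|_{op}^p]^{1/p}.
\]
Indeed, reduce as before to a standardized polynomial $F$. The inequality $\|Y-EY\|_{L^p}\leq\sqrt{p-1}\,E[\|DY\|_\HH^p]^{1/p}$ of \cite[Proposition 3.1]{NPR}, together with (\ref{AY}), gives $\|S_t-ES_t\|_{L^p}\leq\sqrt{(p-1)t}\,\cE_p$. Zakai's inequality \cite{Za}, namely $\|\int u_td\widetilde B_t\|_{L^p}^2\leq(p-1)\int\|u_t\|_{L^p}^2dt$, then yields $\|F-Z'\|_{L^p}\leq(p-1)\cE_p/\sqrt2$. Finally, $\|Z'-Z'/s\|_{L^p}\leq\sqrt{p-1}\,(1-s)\leq\sqrt{p-1}\,\cE_2/\sqrt2$.}
\end{remark}

\section{Proof of Theorem \ref{T2} and a contraction inequality}\label{S:T2}

\subsection{Proof of Theorem \ref{T2}}

Suppose first that $F$ is polynomial. Since $n\geq d$, there is a polar decomposition $V_t=O_tS_t$ with $O_t^*O_t=\Id$. We can take $O_t$ to be a Borel function of $V_t$, by using the Gram--Schmidt procedure to define it on the kernel of $S_t$. Then $\widetilde B_t=\int_0^tO_s^*dB_s$ is a Brownian motion in $\R^d$, and $F=\int_0^1S_t\,d\widetilde B_t$.

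Let $A_t=(EG_t)^{1/2}$. By (\ref{mart}), $\int_0^1A_t\,d\widetilde B_t\sim\NN_d(0,\Sigma)$. Jensen's inequality gives $(ES_t)^2\preceq A_t^2$. As the square root is operator monotone, $0\preceq ES_t\preceq A_t$, and so $\tr(A_t\,ES_t)\geq\tr((ES_t)^2)$. It follows that
\[
E\|S_t-A_t\|_{HS}^2=2\,\tr(A_t^2)-2\,\tr(A_t\,ES_t)\leq2E\|S_t-ES_t\|_{HS}^2\leq4t\,\cE(F)^2,
\]
by (\ref{est1}). It\^o's isometry now gives $W_2(F,Z)^2\leq2\cE(F)^2$. If $\Sigma=\Id$, then Theorem \ref{T:hell} and (\ref{est3}) give
\[
d_H(F,Z)\leq\frac{13}2\sqrt{24}\,\Lambda(F)\leq32\,\Lambda(F).
\]

For a general $F$, apply these two bounds to the sequence of Lemma \ref{L:approx}. The first passes to the limit because $F^\ell\to F$ in $L^2$, so that the associated Gaussian laws also converge in $W_2$. The second passes to the limit by lower semicontinuity. We conclude by (\ref{Lmin}). \qed

\subsection{A contraction inequality}

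The next corollary turns any estimate of Vidotto's functional (\ref{Vid}) into a total variation bound for vectors. The comparison of $\Theta$ with $\cV$ follows the use of Mehler's formula in \cite{LPS,Vi}.

\begin{corollary}\label{C:vid}
In the setting of Theorem \ref{T2}, suppose that $\Sigma$ is invertible. Then
\begin{equation}\label{theta}
d_{TV}(F,Z)\leq d_H(F,Z)\leq32\,\|\Sigma^{-1}\|_{op}\,\Theta(F).
\end{equation}
If $\HH=L^2(A,\mu)$ with $\mu$ a $\sigma$-finite measure, then $\Theta(F)\leq\cV(F)$.
\end{corollary}
{\it Proof}. Invertible linear maps preserve $d_H$, and $\Theta(\Sigma^{-1/2}F)\leq\|\Sigma^{-1/2}\|_{op}^2\Theta(F)$. This gives (\ref{theta}). For the second claim, assume $\cV(F)<\infty$. Let $X_u'$ and $X_u''$ be the interpolated processes in (\ref{mehler}), built from two independent copies $X',X''$. By Jensen's inequality,
\begin{align*}
E\|\langle T_uD^2F_i,T_uDF_j\rangle_\HH\|_\HH^2&\leq E\|\langle D^2F_i(X_u'),DF_j(X_u'')\rangle_\HH\|_\HH^2\\
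&=\int_{A^2}E\Big[(D^2F_i\otimes_1D^2F_i)(x,y)(X_u')\,(D_xF_jD_yF_j)(X_u'')\Big]\mu(dx)\mu(dy).
\end{align*}
Both $X_u'$ and $X_u''$ have the law of $X$, so the Cauchy--Schwarz inequality finishes the proof. \qed

\section{A dimension-free fourth moment theorem on Wiener chaos}\label{S:chaos}

Let $F$ be a vector of multiple integrals with identity covariance, let $Z\sim\NN_d(0,\Id)$, and write $\kappa(F)=E|F|^4-E|Z|^4$. Nourdin and Rosi\'nski \cite{NR} bounded $W_1(F,Z)$ by a multiple of $\sqrt{\kappa(F)}$. Nourdin, Peccati and Swan \cite{NPS} reached total variation through entropy, with a logarithmic loss and constants depending on $d$. Building on \cite{HMP}, Chen, Chen and Liu \cite{CCL} recently found the exact rate, in terms of third and fourth cumulants, along a convergent sequence of vectors of fixed dimension in a single chaos. Their constants may depend on $d$ and on the sequence. The following bound is non-asymptotic, allows different orders, and is uniform in $d$.

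\begin{theorem}
For every $q\geq2$ there is a constant $c(q)$ with the following property. If $d\geq1$ and $F=(I_{q_1}(f_1),\ldots,I_{q_d}(f_d))$ has identity covariance, where $f_i\in\HH^{\odot q_i}$ and $1\leq q_i\leq q$, then
\[
d_{TV}(F,Z)\leq d_H(F,Z)\leq c(q)\sqrt{E|F|^4-E|Z|^4}.
\]
\end{theorem}
{\it Proof}. We may take $\HH=L^2(A,\mu)$ with $\mu$ non-atomic. The operator $T_u$ multiplies $DF_j$ and $D^2F_i$ by numbers in $[0,1]$, so the supremum defining $\Theta(F)$ is attained at $u=0$. If $q_i=1$, then $D^2F_i=0$. Otherwise, the product formula for multiple integrals shows that $\langle D^2F_i,DF_j\rangle_\HH(x)$ equals
\[
q_i(q_i-1)q_j\sum_{r=1}^{(q_i-1)\wedge q_j}(r-1)!\binom{q_i-2}{r-1}\binom{q_j-1}{r-1}I_{q_i+q_j-1-2r}\big(f_i(x,\cdot)\widetilde\otimes_rf_j\big).
\]
By isometry, there is a constant $c'(q)$ such that
\[
\Theta(F)^2\leq c'(q)\sum_{i,j}a_{ij},\qquad\text{where }a_{ij}=\sum_{r=1}^{(q_i-1)\wedge q_j}\|f_i\otimes_rf_j\|^2.
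\]
We bound $a_{ij}$ as in \cite{NR}. Keeping only the lowest and the highest chaos in the expansion of $F_iF_j$, and using the usual formula for the norm of a symmetrized tensor product, we get
\[
E[F_i^2F_j^2]\geq\delta_{ij}+(q_i+q_j)!\,\|f_i\widetilde\otimes f_j\|^2=\delta_{ij}+q_i!\,q_j!\sum_{r=0}^{q_i\wedge q_j}\binom{q_i}r\binom{q_j}r\|f_i\otimes_rf_j\|^2.
\]
The term $r=0$ contributes $1$. When $i=j$, so does the term $r=q_i$. Hence $a_{ij}\leq E[F_i^2F_j^2]-1-2\delta_{ij}$. Since $E|Z|^4=d^2+2d$, we obtain $\sum_{i,j}a_{ij}\leq\kappa(F)$, and (\ref{multiH}) applies. \qed

\begin{remark}\label{R:wishart}{\rm
On the second chaos, $\cE(F)$ is explicit. Let $N_{ak}=X(h_{ak})$, for $a\leq p$ and $k\leq n$, where the $h_{ak}$ form an orthonormal basis of $\HH$. The $d=p(p+1)/2$ standardized entries of the associated Wishart matrix are
\[
F_{ab}=\frac1{\sqrt n}\sum_kN_{ak}N_{bk}\quad(a<b),\qquad F_{aa}=\frac1{\sqrt{2n}}\sum_k(N_{ak}^2-1).
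\]
If $\Pi_a$ is the projection onto the span of $(h_{ak})_k$, then $(D^2F_{ab})^2=(\Pi_a+\Pi_b)/n$ for all $a\leq b$. These operators add up to $\frac{p+1}n\Id$, and (\ref{multiH}) gives
\[
d_{TV}(F,Z)\leq32\sqrt{\frac{p(p+1)^2}{2n}}.
\]
We recover the theorem of \cite{BDER,JL} that $d_{TV}(F,Z)\to0$ when $p^3/n\to0$. This convergence is known to fail when $p^3/n\to\infty$, see \cite{BDER}. Thus, in the bound $d_{TV}(F,Z)^2\leq32^2\,d\,E\|\sum_i(D^2F_i)^2\|_{op}$, the factor $d$ cannot be replaced by $o(d)$.}
\end{remark}

\section{Multivariate CLTs for Gaussian subordinated fields}\label{S:sub}

We end with a vector version of the model studied in \cite[Section 6]{NPR}. Let $Y_s=X(h_s)$, $s\in\R$, be a stationary Gaussian process whose covariance $\rho(s-v)=\langle h_s,h_v\rangle_\HH$ is continuous and integrable, with $\rho(0)=1$. Write $\|\cdot\|_4$ for the $L^4$ norm under the standard Gaussian law. Let $f_1,\ldots,f_d$ be $C^2$ functions such that $\|f_i\|_4$, $\|f_i'\|_4$ and $\|f_i''\|_4$ are finite. For $L>0$, define $F^L$ by
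\[
F_i^L=\frac1{\sqrt L}\int_0^L\big(f_i(Y_s)-Ef_i(Y_0)\big)ds,\qquad i=1,\ldots,d.
\]
For $d=1$, the rate $L^{-1/4}$ in $W_1$ was obtained in \cite{NPR}. It was improved in \cite{Vi} to $L^{-1/2}$ in total variation, under a domination condition on the kernels $h_s$. The latter rate holds in every dimension, without such a condition.

\begin{theorem}
Suppose that the covariance matrix $\Sigma_L$ of $F^L$ is invertible, and let $Z^L\sim\NN_d(0,\Sigma_L)$. Then
\[
d_{TV}(F^L,Z^L)\leq d_H(F^L,Z^L)\leq\frac{32\,\|\Sigma_L^{-1}\|_{op}\,\|\rho\|_{L^1(\R)}^{3/2}}{\sqrt L}\Big(\sum_i\|f_i''\|_4^2\Big)^{\frac12}\Big(\sum_j\|f_j'\|_4^2\Big)^{\frac12}.
\]
\end{theorem}
{\it Proof}. The components of $F^L$ belong to $\D^{2,4}$. Differentiating under the integral sign, we find
\[
\langle T_uD^2F_i^L,T_uDF_j^L\rangle_\HH=\frac1L\int_{[0,L]^2}T_u[f_i''(Y_s)]\,T_u[f_j'(Y_v)]\,\rho(s-v)\,h_s\,ds\,dv.
\]
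By H\"older's inequality and the contractivity of $T_u$ on $L^4(\Omega)$, the expected squared norm of this element is at most
\[
\frac{\|f_i''\|_4^2\|f_j'\|_4^2}{L^2}\int_{[0,L]^4}|\rho(s-v)\rho(s-s')\rho(s'-v')|\,ds\,dv\,ds'dv'\leq\frac{\|f_i''\|_4^2\|f_j'\|_4^2\,\|\rho\|_{L^1(\R)}^3}L.
\]
Sum over $i,j$ and apply (\ref{theta}). \qed

\end{document}
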